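\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\bg}{\bar g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ET}{\mathbb E^T}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\fin}{\mathrm{fin}}

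\begin{document}

\title{Logarithmic corrections at the critical point of the $N$-color Ashkin-Teller model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N\geq 3$ Ising models on the square lattice, coupled through their energy densities by a weak negative four-spin interaction. It has been predicted since the 1980s that the transition is continuous, that the specific heat stays finite with a cusp of the form $(\log 1/|\beta-\beta_c|)^{-N/(N-2)}$, and that the correlation length is of order $|\beta-\beta_c|^{-1}(\log 1/|\beta-\beta_c|)^{(N-1)/(N-2)}$. We prove these predictions for every $N \geq 3$. We also find the exact asymptotics of the critical energy correlations. The proof rests on the structural stability of the renormalization group flow for a lattice Gross-Neveu model.
\end{abstract}

\section{Introduction}

A marginal coupling constant which flows to zero does not change the critical exponents of a lattice model. But it decays slowly enough to multiply the power laws by powers of a logarithm. These powers can be read off from the second order approximation to the renormalization group (RG) flow. To prove them one must show that the complete flow, which is infinite dimensional, stays near this approximation for all time. This is structural stability. Bauerschmidt, Brydges, and Slade \cite{BBS15} obtained it by treating the flow as a boundary value problem, with some variables prescribed at the start and the others at the end. Dimock and Yuan \cite{DY} carried the idea over to fermions in two dimensions and proved an ultraviolet stability bound for the Gross-Neveu model.

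Here we use the idea for a problem in classical statistical mechanics. The $N$-color Ashkin-Teller model has spins $\si^a_x=\pm1$ with $x\in\bbZ^2$ and $a=1,\dots,N$. For a nearest neighbor bond $b=\{x,y\}$ let $\si^a_b=\si^a_x\si^a_y$. The Gibbs weight is
\be\label{model}
\exp\Big(\beta\sum_b\cE_b\Big)\qquad\qquad \cE_b=\sum_a\si^a_b-u\sum_{a<c}\si^a_b\si^c_b
\ee
We take $N\geq3$ and $u>0$ small. At $u=0$ the specific heat diverges logarithmically at $\beta_0=\frac12\log(1+\sqrt2)$. We show that any small $u>0$ removes the divergence. There is a critical point $\beta_c$ near $\beta_0$ at which the pressure $f$ is twice continuously differentiable. With $\de=\beta-\beta_c$, the specific heat $f''$, the correlation length $\xi$, and the critical energy correlation at distance $|x|$ satisfy
\be\label{summary}
\begin{split}
f''(\beta_c)-f''(\beta)&\sim \mathrm{const}\ (\log 1/|\de|)^{-N/(N-2)}\\
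\xi(\beta)&\asymp |\de|^{-1}(\log 1/|\de|)^{(N-1)/(N-2)}\\
\langle\cE_b;\cE_{b'}\rangle_{\beta_c}&\sim \mathrm{const}\ |x|^{-2}(\log|x|)^{-2(N-1)/(N-2)}
\end{split}
\ee
The peak has height $2/(\beta_0u)+O(1)$. The precise statement is Theorem \ref{main} in section \ref{results}. It also describes the crossover to the Ising logarithm, uniformly in $u$.

The model is equivalent to $N$ lattice Majorana fields with a quartic interaction. After $k$ RG steps we have a coupling constant $g_k$ and a normalization $\zeta_k$ for the energy. To second order
\be\label{quadratic}
g_{k+1}=g_k-(N-2)Bg_k^2\qquad\qquad \zeta_{k+1}=\zeta_k-(N-1)Bg_k\zeta_k
\ee
with $B>0$. Thus $g_k$ is of order $1/k$ and $\zeta_k$ is of order $k^{-(N-1)/(N-2)}$. The specific heat is essentially $\sum_k\zeta_k^2$, cut off at the scale of the correlation length. We show that the complete flow behaves the same way, once the mass and field strength are required to vanish at $k=\infty$.

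The model has a long history. It was introduced by Grest and Widom \cite{GW81}, who argued that for $N\geq3$ the transition is continuous for our sign of the coupling and first order for the other sign. Fradkin \cite{Fr84} solved the limit $N=\infty$ and found a finite specific heat. Shankar \cite{Sh85} identified the continuum theory as the $O(N)$ Gross-Neveu model. The first two lines of (\ref{summary}) are the resulting predictions; see equation (3.6) of \cite{JS96}.

As far as we know, the rigorous results on the critical behavior concern $N\leq2$. With one color the quartic interaction is irrelevant and there is Ising behavior \cite{Sp00}, \cite{GGM12}, \cite{AGG23}, \cite{OA26a}. With two colors the quadratic term in the flow of $g_k$ is absent and the exponents vary continuously \cite{Ma04}, \cite{GM05}, \cite{BFM09}; see \cite{OA26b} for the scaling limit along the critical line. The closest results on logarithmic corrections are those for the four dimensional $|\varphi|^4$ model \cite{BBS14} and for repulsive fermions in one dimension \cite{BFM14}. The ultraviolet problem for the Gross-Neveu model was solved in \cite{GK85}, \cite{FMRS86}.

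Several of our tools are borrowed. The splitting into critical and massive fields, and the device of stopping the flow at the scale of the mass, are as in \cite{Ma04}, \cite{GM05}, \cite{GGM12}. We use tree expansions in place of the polymer expansion of \cite{DY}, with norms similar to those of \cite{GMR21}. Wick ordering with respect to the remaining covariance is used as in \cite{FKT02}. We solve the boundary value problem by compactness rather than by the homotopy of \cite{BBS15}.

Our method sees the energy but not the spin, so we say nothing about the magnetization. We also do not treat $u<0$. As in \cite{GGM12}, correlations at $\beta_c$ are defined by taking the infinite volume limit first and then $\beta\to\beta_c$.

\section{Preliminaries}

\subsection{Notation}

We start on a torus $\La$ with even sides $\ell_1,\ell_2$. The partition function is $Z$ and $f(\beta)=\lim|\La|^{-1}\log Z$. This limit does not depend on how $\ell_1,\ell_2\to\infty$. The bond from $x$ to $x+e_j$ is written $(x,j)$.

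We consider two observables, $X=\cE$ and $X=\cD$, where $\cD_b=\si^1_b-\si^2_b$. Associated with them are the numbers
\be
\al_\cE=\al=\frac{N-1}{N-2}\qquad \al_\cD=-\frac1{N-2}\qquad n_\cE=N\qquad n_\cD=2
\ee
The infinite volume covariance $\langle X_b;X_{b'}\rangle_\beta$ is defined by letting first $\ell_2\to\infty$ and then $\ell_1\to\infty$. To generate it we add sources $\sum_bA_bX_b$ to the exponent in (\ref{model}).

Let $t=\tanh\beta_0=\sqrt2-1$, so that $1-t^2=2t$. Momenta lie in $[-\pi,\pi]^2$ and $\om(p)=4-2\cos p_1-2\cos p_2$. We use the matrices
\be
\ga_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad
\ga_2=\begin{pmatrix}-1&0\\0&1\end{pmatrix}\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\ee

Parameters are chosen in the following order: a small decay rate $\kappa$, a large norm parameter $h$, a large even integer $L\geq256$, a small threshold $\ep$, and finally small bounds $u_0,\de_0$ for $u,|\de|$. The constant $C_0$ is independent of $L$. Constants $C,c$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $N,\kappa,h,L$. They never depend on $u$, $\de$, the scale, or the position.

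\subsection{The fermion representation}

Attach Grassmann variables $\eta_0,\dots,\eta_3$ to each site. For bond variables $t_b$ define
\be\label{action}
\begin{split}
&E_{(x,1)}=\eta_0(x)\eta_2(x+e_1)\qquad\qquad E_{(x,2)}=\eta_1(x)\eta_3(x+e_2)\\
&S=\sum_x\sum_{j<k}(-1)^{k-j}\eta_j(x)\eta_k(x)+\sum_bt_bE_b
\end{split}
\ee
Let $Z_{\pm\pm}=\int e^Sd\eta$ with periodic or antiperiodic conditions in the two directions. Call a set of bonds $\Upsilon$ even if it meets each site an even number of times. The classical solution of the Ising model is the identity
\be\label{four}
\sum_{\Upsilon\text{ even}}\ \prod_{b\in\Upsilon}t_b=\tfrac12\left(Z_{--}+Z_{+-}+Z_{-+}-Z_{++}\right)
\ee
See \cite{MW73}, \cite{Sa80}, or section 1.2 of \cite{GGM12}, where $\eta_0,\dots,\eta_3$ are called $\bar H,\bar V,H,V$. A change of boundary condition reverses the sign of $t_b$ across a seam. Let $n_j(\Upsilon)$ be the number of bonds in $\Upsilon$ crossing the seam for direction $j$. Comparing coefficients in (\ref{four}) gives
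\be\label{anti}
Z_{--}=\sum_{\Upsilon\text{ even}}(-1)^{n_1(\Upsilon)n_2(\Upsilon)}\prod_{b\in\Upsilon}t_b
\ee
From now on $S$ is the critical action, with $t_b=t$.

Take one copy $\eta^a$ for each color. Define coefficients $\mathsf t_{b,I}$ for $I\subset\{1,\dots,N\}$, and then a polynomial $V_b$ in the $E_b^a$, by
\be
e^{\beta\cE_b+A_bX_b}=\sum_I\mathsf t_{b,I}\prod_{a\in I}\si^a_b\qquad\qquad
\sum_I\mathsf t_{b,I}\prod_{a\in I}E^a_b=\exp\Big(t\sum_aE^a_b+V_b\Big)
\ee
Near $(\beta,u,A_b)=(\beta_0,0,0)$ the coefficients of $V_b$ are analytic, and the $\mathsf t_{b,I}$ are positive for real parameters. At this point $V_b$ is a constant. Since $t+E=(1+tE)(t+2tE)$, the first order variation of $V_b$ is
\be\label{firstorder}
(\beta-\beta_0)\sum_a\si_b^a-\beta_0u\sum_{a<c}\si_b^a\si_b^c+A_bX_b|_{u=0}
\qquad\text{with }\si^a_b\text{ replaced by }t+2tE^a_b
\ee
With antiperiodic conditions for all colors we define
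\be
Z^F=2^{N|\La|}\int\exp\Big(\sum_aS(\eta^a)+\sum_bV_b\Big)d\eta
\ee

\begin{lem}\label{sector}
Fix $\ell_1$ and let only finitely many $A_b$ be nonzero. Then $Z^F/Z\to1$ as $\ell_2\to\infty$, and the derivatives of $\log Z^F-\log Z$ at $A=0$ tend to zero.
\end{lem}

\pr The high temperature expansion writes $Z$ as a sum of positive terms indexed by even sets $\Upsilon_1,\dots,\Upsilon_N$. By (\ref{anti}), $Z^F$ is the same sum with signs. A sign can be negative only if some $n_2(\Upsilon_a)$ is odd. The terms with $n_2(\Upsilon_a)$ odd add up to $\frac12(Z-Z^{(a)})$, where in $Z^{(a)}$ the spin $\si^a$ is antiperiodic in direction 2. Hence $|Z^F-Z|\leq\sum_a(Z-Z^{(a)})$.

The transfer matrix in direction 2 has positive entries and commutes with the flip of $\si^a$. By the Perron-Frobenius theorem its normalized powers converge to a rank one projection, and this is unchanged by the flip. So $Z^{(a)}/Z\to1$. For small complex $A$ both $Z^F(A)/Z(0)$ and $Z(A)/Z(0)$ are bounded uniformly in $\ell_2$. The claim about derivatives follows by Vitali's theorem. \qed
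\bigskip

For each color we change to two-component fields $\psi,\chi$ by
\be
\sqrt t\,\eta_j=\cos\tfrac{\pi j}4\,\psi_1+\sin\tfrac{\pi j}4\,\psi_2+\cos\tfrac{3\pi j}4\,\chi_1+\sin\tfrac{3\pi j}4\,\chi_2
\ee
Then $S$ is one half of a quadratic form. Substitution shows that the $\psi\psi$ and $\chi\chi$ blocks have the symbols
\be
\begin{split}
&i\ga_1\sin p_1+i\ga_2\sin p_2-\tfrac12\om(p)J\\
\hat D(p)=-&i\ga_1\sin p_1+i\ga_2\sin p_2-(6+4\sqrt2+\cos p_1+\cos p_2)J
\end{split}
\ee
and that the mixed blocks vanish at $p=0$. For real $p$ we have $\det\hat D>0$. We choose $\kappa \leq \frac15$ so that $\hat D$ is invertible for $|\mathrm{Im}\,p|\leq5\kappa$. A shift $\chi\to\chi+\Phi\psi$ now gives
\be
S=\tfrac12(\psi,Q\psi)+\tfrac12(\chi,D\chi)\qquad\qquad \hat Q(p)=i\ga\cdot p+O(|p|^2)
\ee
Here $Q$ is the Schur complement, $\hat\Phi(0)=0$, and the kernels of $\Phi$ and $D^{-1}$ are $O(e^{-5\kappa|x|})$. In the $\eta$ variables the symbol of $S$ has Onsager's determinant
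\[
(1+t^2)^2-2t(1-t^2)(\cos p_1+\cos p_2)=2t^2\om(p)
\]
So $\det\hat Q$ is a constant times $\om/\det\hat D$. The covariance $\Ga=-Q^{-1}$ of $\psi$ therefore has the form
\be\label{cov}
\hat\Ga(p)=P(p)/\om(p)\qquad\qquad P(p)=i\ga\cdot p+O(|p|^2)
\ee
with $P$ analytic in the strip. All kernels are real. Note also that for constant $\psi$ and $\chi=0$
\be\label{bond}
E^a_b=t^{-1}\psi^a_1\psi^a_2
\ee

\subsection{Symmetries}

Extend the index of $\eta$ by $\eta_{j+4}=-\eta_j$. Let $R$ be the rotation by $\pi/2$ and let $\bar x=(x_1,-x_2)$. The substitutions
\be
\eta_j(x)\to\eta_{j+1}(Rx)\qquad\qquad\eta_j(x)\to i\eta_{-j}(\bar x)
\ee
preserve the first sum in (\ref{action}) and permute the $E_b$. The first rotates the components of $\psi$ by $\pi/4$. The second sends $(\psi_1,\psi_2)$ to $(i\psi_1,-i\psi_2)$. A polynomial is called \textit{invariant} if it is fixed by these substitutions and by permutations of the colors. All our covariances have these symmetries. Translation by $y$ is denoted $\tau_y$.

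\subsection{The Grassmann algebra}

We work on $\bbZ^2$ and return to the torus in Appendix \ref{volume}. A \textit{field at $x$} is an expression
\[
\Psi=\nabla_{e^1}\cdots\nabla_{e^n}(v\cdot\psi^a)(x)\qquad\qquad n=0,1,2
\]
Here $v$ is a unit vector in $\mathbb C^2$ and each $\nabla_{e^i}$ is a difference operator in one of the four lattice directions. The \textit{dimension} of $\Psi$ is $d(\Psi)=n+\frac12$. A \textit{monomial} is a product of fields in which each color occurs an even number of times. Its dimension is the sum of the $d(\Psi)$, which is an integer. Its \textit{radius} $r$ is the largest $|x|$ which occurs, and its \textit{weight} is
\be
e^{\nu r}\prod_\Psi hL^{-kd(\Psi)}
\ee
For a finite linear combination $F$ of monomials, $\|F\|_{k,h,\nu}$ is the infimum of $\sum|\text{coefficient}|\times\text{weight}$ over all ways of writing $F$. The symmetries fixing the origin are isometries. We pass to the completion, and extend bounded multilinear maps by continuity. The main case is
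\be
\|F\|_k=\|F\|_{k,h,\kappa L^{-k}}
\ee
and this space is called $\cG_k$. An element $F$ serves either as an observable near the origin or as the density of an interaction $\bar F=\sum_y\tau_yF$.

The basic local polynomials are
\be
\begin{split}
&M^a=\psi^a_1(0)\psi^a_2(0)\qquad M=\sum_aM^a\qquad U=\sum_{a<c}M^aM^c\\
&T=\frac14\sum_{a,j}\psi^a(0)\cdot\ga_j\big(\psi^a(e_j)-\psi^a(-e_j)\big)
\end{split}
\ee
Then $M,T,U$ are invariant, $\|M^a\|_k\leq CL^{-k}$, and $\|T\|_k,\|U\|_k\leq CL^{-2k}$.

\subsection{Scaling}

Replacing each $\psi(x)$ by $\psi(0)$ turns $F$ into
\be
e(F)+\sum_am^a(F)M^a-\sum_{a<c}g^{ac}(F)M^aM^c+\text{terms of higher degree}
\ee
This defines linear functionals $e,m^a,g^{ac}$, and we put $m=m^1$, $g=g^{12}$. Write the quadratic part of $F$ as $\frac12\sum\psi^a(x)\cdot F^a(x,y)\psi^a(y)$ with an antisymmetric kernel. We define
\be
H^a_j(F)=\sum_{x,y}y_jF^a(x,y)\qquad\qquad z(F)=\frac14\sum_{j,x,y}(y-x)_j\,\mathrm{tr}\big(\ga_jF^1(x,y)\big)
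\ee
Then $z(T)=1$. The functionals $e,m^a,g^{ac},z$ are translation invariant. It is immediate from the weights that
\be\label{functionals}
|e(F)|+L^{-k}|m^a(F)|+L^{-2k}\big(|g^{ac}(F)|+|H^a_j(F)|+|z(F)|\big)\leq C\|F\|_k
\ee
We also use the seminorms
\be
\|F\|_k'=\|F-e(F)\|_k\qquad\qquad |F|_k=L^{2k}\|F\|'_k
\ee
The next definition and lemma adapt the normalization conditions used in \cite{BDH98}, \cite{DY}.

\begin{defn}
$F$ is normalized to order $0$ if $e(F)=0$. It is normalized to order $1$ if also all $m^a(F)=0$, and to order $2$ if in addition all $H^a_j(F)=0$ and $g^{ac}(F)=0$.
\end{defn}

\begin{lem}\label{scaling}
If $F$ is normalized to order $d$ then $\|F\|_{k+1}\leq C_0L^{-d-1}\|F\|_k$.
\end{lem}

\pr Let $\Loc_dF$ be the unique polynomial of dimension at most $d$ in $\psi^a(0)$, $\nabla_{e_1}\psi^a(0)$, $\nabla_{e_2}\psi^a(0)$ such that $F-\Loc_dF$ is normalized to order $d$. It suffices to bound $\|(1-\Loc_d)F\|_{k+1}$ by $C_0L^{-d-1}$ times the weight of $F$, when $F$ is a monomial. If the dimension exceeds $d$ then $\Loc_dF=0$ and the weight itself drops by $L^{-d-1}$.

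Otherwise $F$ has dimension $d'\leq d$ and at most four fields. We use
\[
\psi(x)=\psi(0)+R_1=\psi(0)+\sum_jx_j\nabla_{e_j}\psi(0)+R_2\qquad
\nabla_{\pm e_j}\psi(x)=\pm\nabla_{e_j}\psi(0)+R_1'
\]
Summing along lattice paths shows that $R_1$ is a sum of at most $C_0(1+|x|)$ first differences. Likewise $R_1'$ is a sum of at most $C_0(1+|x|)$ second differences, and $R_2$ is a sum of at most $C_0(1+|x|)^2$ second differences. All are located within $|x|+2$ of the origin.

Expand the fields one at a time, stopping when dimension $d+1$ is reached. The terms with no remainder add up to $\Loc_dF$. The others are monomials of dimension $d+1$ whose coefficients have absolute sum at most $C_0(1+r)^{d+1-d'}$. So the ratio to be bounded is at most
\[
C_0L^{-d-1}\big(L^{-k}(1+r)\big)^{d+1-d'}e^{-\kappa r/2L^k}
\]
which suffices. \qed
\bigskip

We fix $L$ so that $C_0/L\leq\frac18$.

Suppose $G$ is invariant. The reflection forces $H^a_1$ into the span of $\ga_1,J$ and $H^a_2$ into the span of $I,\ga_2$. The rotation by $\pi$ acts on $\psi$ by $\pm J$, and this excludes $J$ and $I$. The rotation by $\pi/2$ then makes the two remaining coefficients equal. So the $H^a_j$ agree with those of $z(G)T$, and we have the decomposition
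\be\label{decomp}
G=e+L^{-k}\mu M+zT-gU+K
\ee
with $\mu=L^km(G)$ and $K$ normalized to order 2. By (\ref{functionals}), $|G|_k\asymp|\mu|+|z|+|g|+|K|_k$.

\subsection{Gaussian integrals}

In this subsection $\Ga$ is any translation invariant covariance, diagonal in color. Let $\De_\Ga$ be the second order operator such that $e^{\De_\Ga}F(\psi)=\int F(\psi+\psi')d\mu_\Ga(\psi')$. The \textit{Gram constant} at scale $k$ is defined by
\be
h_\Ga^2=\max_{n\leq2}L^{k(2n+1)}\int|p|^{2n}\|\hat\Ga(p)\|\frac{dp}{(2\pi)^2}
\ee
Splitting $\hat\Ga$ into two factors of size $\|\hat\Ga\|^{1/2}$ writes $\langle\Psi\Psi'\rangle$ as an inner product of vectors with norms at most $h_\Ga L^{-kd(\Psi)}$ and $h_\Ga L^{-kd(\Psi')}$. The square of a Pfaffian is a determinant. So by Gram's inequality the expectation of a product of fields is at most $\prod h_\Ga L^{-kd(\Psi)}$. Summing over the set of fields to be contracted gives
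\be\label{wick}
\|e^{\pm\De_\Ga}F\|_{k,h',\nu}\leq\|F\|_{k,h'+h_\Ga,\nu}
\ee

Next let
\[
\Ga^\sharp(x)=e^{2\nu|x|}\sup L^{k(d(\Psi)+d(\Psi'))}|\langle\Psi\Psi'\rangle|
\]
with the supremum over fields $\Psi$ at $x$ and $\Psi'$ at $0$. We put $\|\Ga\|_\infty=\sup_x\Ga^\sharp(x)$ and $\|\Ga\|_1=L^{-2k}\sum_x\Ga^\sharp(x)$.

Let $\ET(F_1;\dots;F_n)$ be the truncated expectation in $\psi'$ of the $F_i(\psi+\psi')$. We quote the tree formula \cite{BK87}, \cite{AR98}, \cite{SW00}. Give each $F_i$ its own copy $\psi^{(i)}$ of the field. Let $\De_{ij}$ make one contraction between copies $i$ and $j$. Then
\be\label{tree}
\ET(F_1;\dots;F_n)=\sum_{\mathsf T}\int dP_{\mathsf T}(w)\Big[e^{\sum_{i\leq j}w_{ij}\De_{ij}}\prod_{ij\in\mathsf T}\De_{ij}\prod_iF_i(\psi^{(i)})\Big]_{\psi^{(i)}=\psi}
\ee
The sum is over trees on $\{1,\dots,n\}$. Each $P_{\mathsf T}$ is a probability measure on positive semidefinite matrices with $w_{ii}=1$.

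\begin{lem}\label{treelem}
Let $h'\geq4$ and $h_\Ga\leq h'/4$. Write $\|\cdot\|_{\rm in}=\|\cdot\|_{k,h',4\nu}$ and $\|\cdot\|_{\rm out}=\|\cdot\|_{k,h'/4,\nu}$. For $n\geq2$ let $\Pi=(n-2)!\prod_i\|F_i-e(F_i)\|_{\rm in}$. Then
\be
\begin{split}
\sum_{y_2,\dots,y_n}\|\ET(F_1;\tau_{y_2}F_2;\dots;\tau_{y_n}F_n)\|_{\rm out}&\leq(L^{2k}\|\Ga\|_1)^{n-1}\,\Pi\\
\sum_{y_3,\dots,y_n}\|\ET(F_1;\tau_{y_2}F_2;\dots;\tau_{y_n}F_n)\|_{\rm out}&\leq e^{-\nu|y_2|}\|\Ga\|_\infty(L^{2k}\|\Ga\|_1)^{n-2}\,\Pi
\end{split}
\ee
\end{lem}

\pr Constants do not contribute. We may take $F_i$ to be a monomial with $n_i$ fields and radius $r_i$. Fix a tree with degrees $d_i$. There are at most $\prod_in_i!/(n_i-d_i)!$ ways to choose the fields on its lines. The matrix $w$ is a Gram matrix of unit vectors, so it does not increase the Gram constant. Hence each remaining field contributes at most $h_\Ga+h'/4\leq h'/2$, besides its power of $L$. Relative to the weight of $F_i$, vertex $i$ thus gives
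\[
d_i!\binom{n_i}{d_i}2^{-n_i}(2/h')^{d_i}\leq(d_i-1)!\binom{n_i}{d_i}2^{-n_i}
\]
There are $(n-2)!/\prod_i(d_i-1)!$ trees with these degrees. So the sum over trees and degrees gives at most $(n-2)!$.

The radius of any resulting monomial is at most $2\sum_ir_i$ plus the total length of the lines, and so is $|y_2|$. Thus the factor $e^{\nu r}e^{\nu|y_2|}$ is covered by the factors $e^{4\nu r_i}$ and the exponentials in $\Ga^\sharp$. Summing over positions from the leaves inward gives $L^{2k}\|\Ga\|_1$ for each line. If $y_2$ is fixed we first bound one line on the path from 1 to 2 by $\|\Ga\|_\infty$. We then sum over the two remaining subtrees, rooted at 1 and 2. \qed

\subsection{Renormalization group}\label{rg}

We need the sources only to second order. A \textit{triple} $(F,O,W)$, with $O=(O^1,O^2)$ and $W=(W^{ij}(x))$, stands for the interaction
\be\label{triple}
\bar F+\sum_{y,i}A_{(y,i)}\tau_yO^i+\frac12\sum_{y,x,i,j}A_{(y,i)}A_{(y+x,j)}\tau_yW^{ij}(x)
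\ee
Integrating the exponential of (\ref{triple}) against a Gaussian gives the exponential of a new triple. Writing $\bar F^{\,n}$ for $n$ arguments equal to $\bar F$, it is
\be\label{map}
\begin{split}
F'&=\sum_{n\geq0}\frac{\ET(F;\bar F^{\,n})}{(n+1)!}\qquad\qquad O'=\sum_{n\geq0}\frac{\ET(O;\bar F^{\,n})}{n!}\\
W'^{\,ij}(x)&=\sum_{n\geq0}\frac{\ET(W^{ij}(x);\bar F^{\,n})+\ET(O^i;\tau_xO^j;\bar F^{\,n})}{n!}
\end{split}
\ee
By Lemma \ref{treelem} these series converge and are analytic if $L^{2k}\|\Ga\|_1\|F-e(F)\|_{\rm in}<1$.

Now let $\Ga$ again be the covariance (\ref{cov}). With $\theta_k=\exp(-(L^{2k}-1)\om)$ we define
\be
\hat\Ga_{\geq k}=\theta_k\hat\Ga\qquad\Ga_k=\Ga_{\geq k}-\Ga_{\geq k+1}\qquad
\Theta_k(x)=\det\Ga_{\geq k+1}(x)-\det\Ga_{\geq k}(x)
\ee
Since $\langle M^a;\tau_xM^a\rangle_\Ga=-\det\Ga(x)$, the function $\Theta_k$ is the part of the one loop bubble on scale $k$. Let $B=(2\pi)^{-1}\log L$. The following is proved in Appendix \ref{props}.

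\begin{lem}\label{prop}
There are $h_0\geq1$ and $c_0>0$, independent of $L$, such that:
\begin{enumerate}
\item $\Ga_k$ and $\Ga_{\geq k}$ have Gram constant at most $h_0$ at scale $k$. With $\nu=\kappa L^{-k-1}$ we have $\|\Ga_k\|_1,\|\Ga_k\|_\infty\leq C$. Also $\hat\Ga_k(0)=0$.
\item $|\Theta_k(x)|\leq CL^{-2k}e^{-\kappa|x|/L^{k+1}}$, and
\[
\sum_x\Theta_k(x)=B+O(L^{-k})\qquad\qquad\sum_k\Theta_k(x)=(2\pi|x|)^{-2}+O(|x|^{-3})
\]
\item For real $\mu$ with $0<|\mu|\leq c_0$ let $\hat\Ga_*=-\theta_k(\hat Q+L^{-k}\mu\theta_kJ)^{-1}$. It has Gram constant at most $h_0$ at scale $k$. With $\nu=c_0|\mu|L^{-k}$ we have $\|\Ga_*\|_\infty\leq C$ and $\|\Ga_*\|_1\leq C|\mu|^{-3/2}$.
\end{enumerate}
\end{lem}

We take $h_0$ to bound also the Gram constant of $D^{-1}$ at scale 0, and we fix $h=16h_0$.

To start the flow we replace $\eta$ by $\sqrt s\,\eta$ in $Z^F$, with a field strength $s$ near 1 to be chosen later. This changes the integral by a constant factor. Let $S_0$ be the first sum in (\ref{action}) at $x=0$ plus $\frac t2\sum_{b\ni0}E_b$, summed over colors. The interaction then has the invariant density
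\be
F_{\rm in}=(s-1)S_0+\frac12\sum_{b\ni0}V_b(\sqrt s\,\eta)|_{A=0}
\ee
The triple is completed by the first and second derivatives of $V_b(\sqrt s\,\eta)$ in $A_b$. In particular $W^{ij}_{\rm in}(x)=0$ unless $x=0$ and $i=j$.

We first integrate out $\chi$, and then apply (\ref{map}) with $\Ga_0,\Ga_1,\dots$ in turn. After $\chi$ and $k$ further steps the remaining covariance is $\Ga_{\geq k}$. We apply $e^{\De_{\geq k}}$, where $\De_{\geq k}=\De_{\Ga_{\geq k}}$, to the triple at this stage and call the result $(G_k,O_k,W_k)$. Thus we record the coefficients in a Wick ordered expansion.

\begin{lem}\label{initial}
$G_0,O_0,W_0$ are analytic $\cG_0$-valued functions of $(\beta,s,u)$ near $(\beta_0,1,0)$, real for real parameters, and $\|W_0(x)\|_0\leq Ce^{-\kappa|x|}$. The element $G_0$ is invariant. At $(\beta_0,1,0)$ it is a constant, and there
\be\label{jac}
\partial_\beta\mu_0=4\qquad\partial_s\mu_0=0\qquad\partial_sz_0=1\qquad
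\partial_\beta g_0=\partial_sg_0=0\qquad\partial_ug_0=8\beta_0
\ee
At the same point $m^1(O_0^i)=2$ for both choices of $X$.
\end{lem}

\pr After the shift $\chi\to\chi+\Phi\psi$ the initial triple has bounded degree and kernels decaying at the rate $5\kappa$. Apply Lemma \ref{treelem} with $k=0$, $h'=8h$, $\nu=\kappa$, allowing components of $\chi$ as fields. The covariance is $-D^{-1}$ for $\chi$ and zero for $\psi$. Then set $\chi=0$ and use (\ref{wick}). This gives the analyticity and the bound on $W_0$.

To first order in the parameters only the linear term of (\ref{map}) contributes, and it preserves the part of highest degree. By (\ref{bond}) and $\hat\Phi(0)=0$, the element $t+2tE_b^a$ becomes $t+2M^a$ on constant fields. There are two bonds per site. So (\ref{firstorder}) gives $4M$ for the $\beta$ derivative, $-8\beta_0U$ for the quartic part of the $u$ derivative, and $m^1(O^i_0)=2$. The $s$ derivative is a density for $\frac12(\psi,Q\psi)$, up to a constant. It has $m=0$ and $z=1$. \qed

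\section{A single RG transformation}

\subsection{Some definitions}

The recursion for $(G_k,O_k,W_k)$ is (\ref{map}) with $\ET$ replaced by
\be
\ET_k(G^1;\dots;G^n)=e^{\De_{\geq k+1}}\ET_{\Ga_k}(e^{-\De_{\geq k}}G^1;\dots;e^{-\De_{\geq k}}G^n)
\ee
For $n=1$ this is the identity, which is the point of Wick ordering. So the recursion has the form
\be\label{recursion}
\begin{split}
G_{k+1}&=G_k+\cN_k(G_k)\qquad\qquad O_{k+1}=O_k+\cA_kO_k\\
W_{k+1}(x)&=W_k(x)+\cA_kW_k(x)+\cB_k(x)
\end{split}
\ee
Here $\cA_k$ is a linear map depending on $G_k$, and $\cB_k$ is the sum of the terms with two $O$'s.

We estimate $\ET_k$ as follows. By (\ref{wick}), $e^{-\De_{\geq k}}$ is a contraction from the parameter $h$ to $h/2$. Lemma \ref{treelem} with $h'=h/2$ and $\nu=\kappa L^{-k-1}$ gives a bound in $\|\cdot\|_{k,h/8,\nu}$. Since $L\geq256$ this dominates $\|\cdot\|_{k+1,2h,\nu}$. Finally $e^{\De_{\geq k+1}}$ is a contraction from there into $\cG_{k+1}$.

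Define $\cQ_k(G,G')=\sum_y\ET_k(G;\tau_yG')$. For $|G|_k$ smaller than a constant we conclude that $\cN_k$ is analytic and
\be\label{bounds}
\begin{split}
\|\cQ_k(O,G)\|_{k+1}&\leq C\|O\|'_k|G|_k\\
L^{2k}\|\cN_k(G)-\tfrac12\cQ_k(G,G)\|_{k+1}&\leq C|G|_k^3\\
\|\cA_kO-\cQ_k(O,G)\|_{k+1}&\leq C\|O\|'_k|G|_k^2\\
\|\ET_k(O^i;\tau_xO^j)\|_{k+1}&\leq Ce^{-\kappa|x|/L^{k+1}}\|O^i\|'_k\|O^j\|'_k\\
\|\cB_k(x)-\ET_k(O^i;\tau_xO^j)\|_{k+1}&\leq Ce^{-\kappa|x|/L^{k+1}}\|O^i\|'_k\|O^j\|'_k|G|_k
\end{split}
\ee
None of these terms depends on $e(G)$.

\subsection{Statement of the theorem}

\begin{thm}\label{step}
Let $G_k$ be invariant with $|G_k|_k$ sufficiently small. Then $G_{k+1}$ is invariant, and the coordinates (\ref{decomp}) satisfy
\be\label{flow}
\begin{aligned}
\mu_{k+1}&=L\mu_k+\mu_k^*&\qquad g_{k+1}&=g_k-(N-2)Bg_k^2+g_k^*\\
z_{k+1}&=z_k+z_k^*&\qquad K_{k+1}&=K_k+K_k^*
\end{aligned}
\ee
We have $|K_k|_{k+1}\leq\frac14|K_k|_k$. The starred terms are analytic functions of $G_k$, real for real $G_k$. With $v_k=|\mu_k|+|K_k|_k$ they satisfy
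\be\label{starred}
\begin{split}
|\mu_k^*|+|K_k^*|_{k+1}&\leq C|G_k|_k^2\\
|z_k^*|&\leq C\big(|g_k|^2+v_k|G_k|_k+|G_k|_k^3\big)\\
|g_k^*|&\leq C\big(L^{-k}|g_k|^2+v_k|G_k|_k+|G_k|_k^3\big)
\end{split}
\ee
\end{thm}

\rem On the critical trajectory $z_k$ will be of the same order as $g_k$. So it is essential that there are no terms $z_k^2$ or $z_kg_k$ in the last two bounds.

\subsection{The quadratic terms}

\begin{lem}\label{loop}
The values of $m^a,z,g$ on $\cQ_k(G,G')$ are symmetric in $G,G'$. Furthermore:
\begin{enumerate}
\item $g(\cQ_k(U,U))=-2(N-2)B+O(L^{-k})$.
\item $m^c(\cQ_k(M^a,U))$ is $B+O(L^{-k})$ if $c\neq a$, and is zero if $c=a$.
\item $m^c(\cQ_k(M^a,T))=0$, and both $z$ and $g$ vanish on $\cQ_k(T,T)$ and $\cQ_k(U,T)$.
\end{enumerate}
\end{lem}

\pr The symmetry follows from the translation invariance of the functionals. In the notation of (\ref{tree}), the definition of $\ET_k$ gives
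\be\label{twovertex}
\ET_k(G;G')=\Big[\big(e^{\De_{12,\geq k}}-e^{\De_{12,\geq k+1}}\big)G(\psi^{(1)})G'(\psi^{(2)})\Big]_{\psi^{(1)}=\psi^{(2)}=\psi}
\ee
So all lines join the two vertices. A single line carries $\Ga_k$. A double line between $M^a$ and $\tau_yM^a$ gives $\Theta_k(y)$. Item 2 now follows from Lemma \ref{prop}.

The quartic part of $\cQ_k(U,U)$ has two lines. If both have color $c$ we get $\Theta_k(y)M^a\tau_yM^{a'}$ with $a,a'\neq c$. On constant fields the terms with $a=a'$ vanish, and the others add up to $2(N-2)U\sum_y\Theta_k(y)$. Suppose instead that the colors of the lines differ. On constant fields one contraction between $M^a$ and $\tau_yM^a$ gives $\pm\varphi(y)M^a$, where $\varphi=\Ga_{12}-\Ga_{21}$. So these terms are multiples of $\sum_y(\varphi_{\geq k}^2-\varphi_{\geq k+1}^2)$. The $\ga_j$ are symmetric, so $\hat\varphi$ is bounded by (\ref{cov}). By Parseval the sum is $O(L^{-2k})$. This proves item 1.

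A single line to $\sum_y\tau_yT$ replaces a field $\psi$ of the first argument by its convolution with a kernel whose symbol is $\pm\hat\Ga_k(p)\sum_ji\ga_j\sin p_j$. This symbol is $O(|p|^2)$, so the convolution annihilates affine functions. Hence $m^c,z,g$ vanish on such terms. A double line gives a constant in $\cQ_k(M^a,T)$ and $\cQ_k(T,T)$. In $\cQ_k(U,T)$ it gives a multiple of $M$, on which $z$ and $g$ vanish. This proves item 3. \qed

\subsection{Completion of the proof}

Invariance and reality are preserved by (\ref{map}). The starred terms are the coordinates of $\cN_k(G_k)$ at scale $k+1$, with $-(N-2)Bg_k^2$ removed in the case of $g_k^*$. Lemma \ref{scaling} with $d=2$ gives the bound on $|K_k|_{k+1}$. The first line of (\ref{starred}) follows from (\ref{functionals}) and (\ref{bounds}).

For the other two lines we replace $\cN_k(G_k)$ by $\frac12\cQ_k(G_k,G_k)$, with an error $O(|G_k|_k^3)$. We then replace $G_k$ by $z_kT-g_kU$, with an error $O(v_k|G_k|_k)$. By Lemma \ref{loop} only $\frac12g_k^2\cQ_k(U,U)$ contributes to $z$ and $g$. Its contribution to $z$ is $O(|g_k|^2)$, and its contribution to $g$ is $-((N-2)B+O(L^{-k}))g_k^2$. This proves Theorem \ref{step}. \qed

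\section{The flow}

We compare the flow with the sequences
\be
\bg_k=\frac u{1+uk}\qquad\qquad\rho_k=\bg_k^2+2^{-k}u
\ee
They have the elementary properties
\be\label{sums}
\rho_k\leq2\bg_k\qquad\sum_{j\geq k}\rho_j\leq2(\bg_k+2^{-k}u)\qquad\sum_{j<k}\frac{\rho_j}{\bg_j}\leq C\log(2+uk)
\ee

\subsection{The critical flow}

Our structural stability result is the following.

\begin{thm}\label{critical}
For $u>0$ sufficiently small there are real $\beta_c=\beta_0+O(u)$ and $s_c=1+O(u)$ for which the flow $G_k=G_k^c$ exists for all $k$ and satisfies
\be\label{crit1}
g_k\asymp\bg_k\qquad|z_k|\leq C\bg_k\qquad|\mu_k|\leq C\bg_k^2\qquad|K_k|_k\leq C\rho_k
\ee
Moreover $g_0=8\beta_0u+O(u^2)$ and
\be\label{crit2}
\frac{g_{k+1}}{g_k}=1-(N-2)Bg_k+O(\rho_k)\qquad
\frac1{g_k}=\frac1{g_0}+(N-2)Bk+O(\log(2+uk))
\ee
\end{thm}

\pr We solve forward for $g_k,K_k$ and backward for $\mu_k,z_k$. Let $\mathcal K$ be the set of real sequences $(\mu_k,z_k)_{k\geq0}$ with
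\[
|z_k|\leq A_1\bg_k\qquad\qquad|\mu_k|\leq A_2\bg_k^2
\]
It is convex and compact in the product topology. We will choose $A_1$, then $A_2$, and then take $u$ small.

Take a point of $\mathcal K$. By (\ref{jac}) and the implicit function theorem, $(\mu_0,z_0,u)$ determines $(\beta,s)$ continuously. Then Lemma \ref{initial} gives $g_0=8\beta_0u+O(u^2)$ and $|K_0|_0\leq C'u$, with $C'$ depending on $A_1$ but not on $A_2$. Define $g_k,K_k$ by their two equations in (\ref{flow}), using the given $\mu_k,z_k$. We claim that
\be\label{induct}
C_*^{-1}\bg_k\leq g_k\leq C_*\bg_k\qquad\qquad|K_k|_k\leq C'2^{-k}u+C''\bg_k^2
\ee
where $C_*$ is independent of $A_1,A_2$ and $C''$ is independent of $A_2$.

Suppose this holds up to $k$. For small $u$ it gives $|G_j|_j\leq C(A_1+C_*+C'+1)\bg_j$ for $j\leq k$. By Theorem \ref{step} the bound on $K$ advances, provided $C''$ is a large multiple of $(A_1+C_*+C'+1)^2$. We also have $v_j=O(\rho_j)$, and so $g_j^*=O(\bg_j\rho_j)$. This gives the first equation in (\ref{crit2}), and hence
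\[
g_{j+1}^{-1}=g_j^{-1}+(N-2)B+O(\rho_j/\bg_j)
\]
Summing with (\ref{sums}) gives the second equation in (\ref{crit2}) at $k+1$. Its error term depends on $A_1,A_2$, but it is $O(u)\bg_{k+1}^{-1}$. Its main terms are comparable to $\bg_{k+1}^{-1}$ with constants independent of $A_1,A_2$. So (\ref{induct}) advances for small $u$.

Now define
\be
z_k'=-\sum_{j\geq k}z_j^*\qquad\qquad\mu_k'=-\sum_{j\geq k}L^{k-j-1}\mu_j^*
\ee
By (\ref{starred}), $|z_j^*|\leq CC_*^2\bg_j^2+C(A_1,A_2)\bg_j\rho_j$. Therefore $|z_k'|\leq(2CC_*^2+C(A_1,A_2)u)\bg_k$, and we take $A_1=3CC_*^2$. Next $|\mu_j^*|\leq C(A_1)\bg_j^2$, so $|\mu_k'|\leq C(A_1)\bg_k^2$, and this fixes $A_2$. Thus $(\mu,z)\mapsto(\mu',z')$ maps $\mathcal K$ into itself.

Each starred term depends continuously on finitely many coordinates, and the series converge uniformly. So the map is continuous. By the Schauder-Tychonoff theorem it has a fixed point. A fixed point satisfies all four equations (\ref{flow}), and its initial value is that of Lemma \ref{initial}. \qed

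\subsection{Perturbations of the flow}

From now on $s=s_c$, $\beta=\beta_c+\de$, and $g_k$ refers to the critical flow. We define
\be
\la_k=g_k/g_0\qquad\qquad\ep_k=|\de|L^k\la_k^\al
\ee
Then $\la_k\asymp(1+uk)^{-1}$ and $\la_{k+1}/\la_k=1+O(u)$. So $L/2\leq\ep_{k+1}/\ep_k\leq2L$. The number $\ep_k$ will measure the distance from the critical flow.

Say that $Y$ has type $\cE$ if it is symmetric in the colors. Say it has type $\cD$ if it is odd under the exchange of colors $1,2$ and symmetric in the others. Then $O_k^i$ has type $X$ and $G_k-G_k^c$ has type $\cE$. Let $M_\cE=M$ and $M_\cD=M^1-M^2$. An element of type $X$ can be written
\be
Y=e(Y)+\zeta M_X+Y^\perp\qquad\qquad\zeta=m^1(Y)
\ee
with $Y^\perp$ normalized to order 1. We put $[Y]_k=L^k\|Y\|_k'$.

\begin{lem}\label{tangent}
Let $\ep$ and $u$ be sufficiently small and let $\de$ be complex. The flow exists and is analytic in $\de$ as long as $\ep_k\leq\ep$, and $|G_k-G_k^c|_k\leq C\ep_k$. Let $Y_k$ be either $O_k^i$ or $(G_k-G_k^c)/2\de$, and let $X$ be its type. Then
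\be\label{tan1}
\zeta_k=2\la_k^{\al_X}\big(1+O(u+\ep_k)\big)\qquad\qquad[Y_k^\perp]_k\leq C(2^{-k}+\bg_k+\ep_k)|\zeta_k|
\ee
For $Y_k=O_k^i$ and $\de=0$ there is a real $\zeta_*=2+O(u)$, independent of $i$, such that
\be\label{tan2}
\zeta_k=\zeta_*\la_k^{\al_X}\big(1+O(\bg_k+2^{-k})\big)
\ee
\end{lem}

\pr By Lemma \ref{initial}, $\zeta_0=2+O(u+|\de|)$ and $[Y_0]_0\leq C$. We assume inductively that $|G_j-G_j^c|_j\leq C_1\ep_j$ for $j\leq k$. The other constants below do not depend on $C_1$, provided $C_1\ep$ is small.

Let $Y_k^*=Y_{k+1}-Y_k$. In the first case this is $\cA_kO_k$. In the second it is a difference of two values of $\cN_k$, and we estimate the part of third and higher order by a Cauchy bound. In either case (\ref{bounds}) and the symmetry in Lemma \ref{loop} give
\be
\begin{split}
L^{k+1}\|Y_k^*\|_{k+1}&\leq C(\bg_k+C_1\ep_k)[Y_k]_k\\
m^1(Y_k^*)&=m^1(\cQ_k(Y_k,G_k^c))+O\big((\bg_k^2+C_1\ep_k)[Y_k]_k\big)
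\end{split}
\ee
Apart from a constant, $G^c_k$ differs from $z_kT-g_kU$ by $O(\rho_k)$ in $|\cdot|_k$. By Lemma \ref{loop} the term $T$ does not contribute to $m^1(\cQ_k(M_X,\cdot))$, while
\[
m^1(\cQ_k(M_X,U))=(N-2)\al_XB+O(L^{-k})
\]
Put $y_k=[Y_k^\perp]_k/|\zeta_k|$. Using Lemma \ref{scaling} with $d=1$ we find
\be
\begin{split}
\zeta_{k+1}/\zeta_k&=1-(N-2)\al_XBg_k+O\big((\rho_k+C_1\ep_k)(1+y_k)+\bg_ky_k\big)\\
|\zeta_{k+1}/\zeta_k|\,y_{k+1}&\leq\tfrac18y_k+C(\bg_k+C_1\ep_k)(1+y_k)
\end{split}
\ee
Since $y_0\leq C$ it follows by induction that $y_k\leq C(2^{-k}+\bg_k+C_1\ep_k)$. We insert this in the first line and use (\ref{crit2}). The result is
\be
\zeta_{k+1}/\zeta_k=(\la_{k+1}/\la_k)^{\al_X}\big(1+O(\rho_k+C_1\ep_k)\big)
\ee
We have $\sum_j\rho_j\leq4u$ and $\sum_{j<k}\ep_j\leq\ep_k$. So the product of the error factors converges and we obtain (\ref{tan1}). In particular
\[
|G_{k+1}-G^c_{k+1}|_{k+1}\leq C|\de|L^{k+1}\la_{k+1}^\al=C\ep_{k+1}
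\]
with $C$ independent of $C_1$. Taking $C_1$ equal to this $C$, and large enough for $k=0$, closes the induction.

For $\de=0$ the tail of the product is estimated by (\ref{sums}), and this gives (\ref{tan2}). The rotation maps $O^1_k$ to $O^2_k$ and preserves $m^1$, so $\zeta_k$ is independent of $i$. \qed

\subsection{The two point terms}

Fix $X$ and the bond directions, and suppress them in the notation. The covariance will be a sum of the increments
\be
I_0(x,\de)=e(W_1(x))\qquad\qquad I_k(x,\de)=e(W_{k+1}(x))-e(W_k(x))\quad(k\geq1)
\ee
We bound them in terms of
\be
R_k(x)=\la_k^{2\al_X}L^{-2k}e^{-\kappa|x|/L^{k+1}}\qquad\qquad\bar R_k(x)=\sum_{l\leq k}4^{l-k}R_l(x)
\ee
For $x\neq0$ define $j=j(x)$ by $L^j\leq|x|<L^{j+1}$. Since $\la_{k+1}/\la_k=1+O(u)$ we have
\be\label{Rsums}
\sum_x\bar R_k(x)\leq C\la_k^{2\al_X}\qquad\qquad\sum_k2^{|k-j|}\bar R_k(x)\leq C\la_j^{2\al_X}|x|^{-2}
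\ee
Indeed the second sum is at most $2\sum_l2^{|l-j|}R_l(x)$. This is controlled by $L^{-2l}$ for $l\geq j$ and by the exponential for $l<j$. For $x=0$ the bound holds with $j=0$ and $|x|$ replaced by 1.

\begin{lem}\label{increments}
If $\ep_k\leq\ep$ then $\|W_k(x)\|_k'\leq C\bar R_k(x)$ and
\be\label{inc1}
|I_k(x,\de)|\leq C\bar R_k(x)\qquad\qquad|I_k(x,\de)-I_k(x,0)|\leq C(\ep_k/\ep)\bar R_k(x)
\ee
At $\de=0$ we have for all $k$
\be\label{inc2}
I_k(x,0)=n_X\zeta_*^2\la_k^{2\al_X}\Theta_k(x)+O\big((\bg_k+2^{-k})\bar R_k(x)\big)
\ee
\end{lem}

\pr By Lemma \ref{tangent}, $\|O_k\|_k'\leq CL^{-k}\la_k^{\al_X}$. So (\ref{bounds}) gives $\|\cB_k(x)\|_{k+1}\leq CR_k(x)$. It also gives $\|\cA_kW_k\|_{k+1}\leq C(\bg_k+\ep_k)\|W_k\|'_k$. With Lemma \ref{scaling} for $d=0$ we get
\[
\|W_{k+1}(x)\|'_{k+1}\leq\tfrac14\|W_k(x)\|'_k+CR_k(x)
\]
Since $\|W_0(x)\|_0\leq CR_0(x)$, this proves the bounds on $W_k$ and $|I_k|$. They hold on the complex disc $\ep_k\leq\ep$, so the second bound in (\ref{inc1}) follows from the Schwarz lemma.

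At $\de=0$ the term $\cA_kW_k$ is $O(\bg_k\bar R_k)$. By (\ref{bounds}) and (\ref{tan1}) we may replace $\cB_k(x)$ by $\zeta_k^2\ET_k(M_X;\tau_xM_X)$, with an error $O((\bg_k+2^{-k})R_k)$. By (\ref{twovertex}) its constant term is $n_X\zeta_k^2\Theta_k(x)$. Now use (\ref{tan2}). \qed

\section{Specific heat and energy correlations}\label{results}

The logarithms enter through the function
\be
\mathsf Y(r)=1+\frac4\pi(N-2)\beta_0u\log r
\ee
The correlation length is defined by
\be
\xi(\beta)^{-1}=-\lim_{r\to\infty,\ r\text{ even}}\frac1r\log\langle\cE_{(0,1)};\cE_{(re_2,1)}\rangle_\beta
\ee

\begin{thm}\label{main}
Let $N\geq3$. There are $u_0,\de_0>0$ such that for $0<u\leq u_0$ the following hold, with $\beta_c=\beta_0+O(u)$ and $\de=\beta-\beta_c$. The implicit constants in $O(\cdot)$ and $\asymp$ depend only on $N$.
\begin{enumerate}
\item (Specific heat) The pressure is $C^2$ for $|\de|<\de_0$, and real analytic there except at $\de=0$. We have $f''(\beta_c)=2/(\beta_0u)+O(1)$ and
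\be\label{cusp}
f''(\beta)=f''(\beta_c)-a(\de)\,\mathsf Y(1/|\de|)^{-N/(N-2)}\qquad\qquad a(\de)=\frac2{\beta_0u}+O(1)
\ee
As $\de\to0$, $a(\de)$ has a positive limit which is the same from both sides.
\item (Critical correlations) Let $X=\cE$ or $\cD$, and let $b=(0,i)$, $b'=(x,i')$. The covariance $\langle X_b;X_{b'}\rangle_\beta$ exists for $0<|\de|<\de_0$, and it has a limit $\langle X_b;X_{b'}\rangle_{\beta_c}$ as $\de\to0$. There is a constant $a_X=n_X/\pi^2+O(u)$ such that as $|x|\to\infty$
\be
\langle X_b;X_{b'}\rangle_{\beta_c}=a_X|x|^{-2}\,\mathsf Y(|x|)^{-2\al_X}(1+o(1))
\ee
\item (Correlation length) For $0<|\de|<\de_0$ the limit defining $\xi$ exists and
\be
\xi(\beta)\asymp|\de|^{-1}\,\mathsf Y(1/|\de|)^{(N-1)/(N-2)}
\ee
\end{enumerate}
\end{thm}

\rem Item 1 gives the crossover formula
\[
f''(\beta)=\frac2{\beta_0u}\Big(1-\mathsf Y(1/|\de|)^{-N/(N-2)}\Big)+O(1)
\]
As $u\to0$ the main term becomes $(8N/\pi)\log(1/|\de|)$, which is Onsager's result for $N$ independent models. In item 2 the logarithm suppresses the correlations of $\cE$, but it enhances those of $\cD$ by $(\log|x|)^{2/(N-2)}$.

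\subsection{The last step}\label{last}

Let $\de$ be real with $0<|\de|<\de_0$. Let $n=n(\de)$ be the largest integer with $\ep_n\leq\ep$. Then $\ep_n\geq\ep/2L$, and $n\to\infty$ as $\de\to0$, uniformly in $u$. We take $u_0\leq\ep^2$, and $\de_0$ so small that $2^{-n}\leq\ep$. By Theorem \ref{critical} and Lemma \ref{tangent},
\be
G_n=e(G_n)+L^{-n}\mu M+\tilde G\qquad\qquad|\mu|\asymp\ep\qquad|\tilde G|_n\leq C\ep^2
\ee
with $\mu$ real. The actual interaction has the density $e^{-\De_{\geq n}}G_n$. Up to a constant this is $L^{-n}\mu M+e^{-\De_{\geq n}}\tilde G$.

We absorb the mass term into the measure. Since $M^a=\frac12\psi^a\cdot J\psi^a$, this changes the covariance $\Ga_{\geq n}$ to the covariance $\Ga_*$ of Lemma \ref{prop}. We then apply (\ref{map}) once more with $\Ga_*$. This is allowed by Lemma \ref{treelem} with $h'=h/2$ and $\nu=c_0|\mu|L^{-n}$, because
\be
\|\Ga_*\|_1|\tilde G|_n\leq C\ep^{-3/2}\ep^2<\tfrac12
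\ee
for small $\ep$. We now fix $\ep$ and allow constants to depend on it.

Call the resulting triple $(F_\fin,O_\fin,W_\fin)$. No covariance remains, so only the constant terms matter. The following is proved in Appendix \ref{volume}.

\begin{lem}\label{limit}
For $0<|\de|<\de_0$ the pressure is analytic at $\beta$, and
\be
\langle X_{(0,i)};X_{(x,i')}\rangle_\beta=e(W_\fin^{ii'}(x))
\ee
With $X=\cE$ we have $f'(\beta)=\sum_ie(O^i_\fin)$ and $f''(\beta)=\sum_{i,i',x}e(W_\fin^{ii'}(x))$.
\end{lem}

Thus we have the representation
\be\label{rep}
\langle X_b;X_{b'}\rangle_\beta=\sum_{k<n}I_k(x,\de)+I_*(x,\de)
\ee
where $I_*=e(W_\fin)-e(W_n)$. By Lemmas \ref{treelem}, \ref{tangent} and \ref{increments},
\be\label{Istar}
|I_*(x,\de)|\leq C\bar R_n(x)+C\la_n^{2\al_X}L^{-2n}e^{-c|x|/L^n}\qquad\quad
|e(O_\fin)-e(O_n)|\leq CL^{-n}\la_n^{\al_X}
\ee

We also need to convert scales to logarithms. Suppose that $k\log L=\log r+O(\log(2+uk))$ with $r \geq 1$. Then (\ref{crit2}) gives
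\[
\la_k^{-1}=1+(N-2)\frac{g_0}{2\pi}\log r+O(u\log(2+uk))
\]
Since $g_0=8\beta_0u+O(u^2)$, it follows that
\be\label{convert}
\la_k\mathsf Y(r)=1+O(u)\qquad\qquad\lim_{r\to\infty}\la_k\mathsf Y(r)=8\beta_0u/g_0
\ee
This applies to $k=j(x)$ with $r=|x|$. Since $|\de|L^n\la_n^\al\asymp1$, it also applies to $k=n$ with $r=1/|\de|$.

\subsection{The critical correlations}

Let $j=j(x)\leq n$ and compare (\ref{rep}) with $\sum_kI_k(x,0)$. For $k<n$ we use (\ref{inc1}) and $\ep_k/\ep\leq2^{k-n}\leq2^{j-n}2^{|k-j|}$. For $k\geq n$ we use $1\leq2^{j-n}2^{|k-j|}$. We also have $|I_*|\leq C\bar R_n(x)$, since $|x|<L^{n+1}$. Then (\ref{Rsums}) gives
\be\label{compare}
\Big|\langle X_b;X_{b'}\rangle_\beta-\sum_{k\geq0}I_k(x,0)\Big|\leq C2^{j-n}\la_j^{2\al_X}|x|^{-2}
\ee
with the same convention as before at $x=0$. So the limit $\de\to0$ exists and equals $\sum_kI_k(x,0)$.

Now insert (\ref{inc2}). We have $\bg_k+2^{-k}\leq2^{|k-j|}(\bg_j+2^{-j})$. By (\ref{crit2}) we also have $|(\la_j/\la_k)^{2\al_X}-1|\leq C2^{|k-j|}\bg_j$. Thus (\ref{Rsums}) allows us to replace $\la_k$ by $\la_j$ and to drop the error terms. Summing $\Theta_k$ by Lemma \ref{prop} yields
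\be\label{critcor}
\langle X_b;X_{b'}\rangle_{\beta_c}=\frac{\la_j^{2\al_X}}{|x|^2}\Big(\frac{n_X\zeta_*^2}{4\pi^2}+O(\bg_j+2^{-j})\Big)
\ee
With (\ref{convert}) this proves item 2 of Theorem \ref{main}.

\subsection{The specific heat}

Take $X=\cE$ and define
\[
\mathsf c_n=\sum_{k\geq n}\sum_{i,i',x}I_k(x,0)
\]
This converges by (\ref{Rsums}), since $2\al>1$. We sum (\ref{rep}) over $i,i',x$ and use (\ref{inc1}) and (\ref{Istar}). Since $\sum_{k<n}\ep_k\la_k^{2\al}\leq C\la_n^{2\al}$ we obtain
\be\label{heat1}
f''(\beta)=\mathsf c_0-\mathsf c_n+O(\la_n^{2\al})
\ee

We evaluate $\mathsf c_n$ for any $n\geq0$. By (\ref{inc2}) and Lemma \ref{prop},
\[
\sum_{i,i',x}I_k(x,0)=4N\zeta_*^2B\la_k^{2\al}+O\big((\bg_k+2^{-k})\la_k^{2\al}\big)
\]
Since $\la_k\asymp(1+uk)^{-1}$, the errors sum to $O(\la_n^{2\al})$. Next, (\ref{crit2}) and $(2\al-1)(N-2)=N$ give
\[
\la_k^{2\al-1}-\la_{k+1}^{2\al-1}=NBg_0\la_k^{2\al}+O(\rho_k\la_k^{2\al-1})
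\]
Here the errors sum to $O(u\la_n^{2\al})$. Therefore
\be\label{heat2}
\mathsf c_n=\frac{4\zeta_*^2}{g_0}\la_n^{N/(N-2)}+O(\la_n^{2\al})\qquad\qquad\frac{4\zeta_*^2}{g_0}=\frac2{\beta_0u}+O(1)
\ee
In particular $\mathsf c_0=2/(\beta_0u)+O(1)$, and $f''(\beta)\to\mathsf c_0$ as $\de\to0$.

It remains to exclude a jump in $f'$. By (\ref{bounds}) and Lemma \ref{tangent}, $e(O_{k+1})-e(O_k)=O(L^{-k})$ for $k<n$. Each increment is continuous at $\de=0$, as is $e(O_0)$. So by (\ref{Istar}) and dominated convergence, $f'(\beta)$ has the same limit from both sides. As $f$ is continuous, it follows that $f$ is $C^2$ with $f''(\beta_c)=\mathsf c_0$.

Now (\ref{heat1}) and (\ref{heat2}) give (\ref{cusp}) with
\[
a(\de)=\frac{4\zeta_*^2}{g_0}\big(\la_n\mathsf Y(1/|\de|)\big)^{N/(N-2)}+O(\la_n)
\]
The claims about $a(\de)$ follow from (\ref{convert}). The cusp shows that $f$ is not analytic at $\beta_c$. This proves item 1.

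\subsection{The correlation length}

Let $\phi(r)=\langle\cE_{(0,1)};\cE_{(re_2,1)}\rangle_\beta$ for even $r\geq0$. By (\ref{rep}), (\ref{inc1}) and (\ref{Istar}) we have $|\phi(r)|\leq Ce^{-cr/L^n}$. This will give $\xi\leq CL^n$.

For the lower bound, note that for finite $\ell_1$ and $\ell_2=\infty$ we have $\phi(r)=(v,\mathcal T^rv)$. Here $\mathcal T$ is the normalized transfer matrix in symmetric form and $v$ is a real vector. Hence $\phi(r)\geq0$ and $\phi(r)^2\leq\phi(r-2)\phi(r+2)$. These inequalities survive the limit $\ell_1\to\infty$.

Take $r_1=L^{n-n_1}$ with $n_1$ a large constant, and decrease $\de_0$ so that $j=n-n_1$ is large. By (\ref{compare}) and (\ref{critcor}), both $\phi(r_1)$ and $\phi(2r_1)$ are comparable to $\la_j^{2\al}r_1^{-2}$. So $\phi$ is positive and the ratios $\phi(r+2)/\phi(r)$ are nondecreasing. The limit defining $\xi$ therefore exists, and
\[
\xi^{-1}\leq\frac1{r_1}\log\frac{\phi(r_1)}{\phi(2r_1)}\leq CL^{-n}
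\]
Thus $\xi\asymp L^n\asymp|\de|^{-1}\la_n^{-\al}$, and item 3 follows from (\ref{convert}). This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Bounds on propagators}\label{props}

We prove Lemma \ref{prop}. For real $p,q$ with $|q|\leq1$ we have $\mathrm{Re}\,\om(p+iq)\geq c|p|^2-C|q|^2$. Hence, with constants independent of $L$,
\be\label{gauss}
|\theta_k(p+iq)|\leq Ce^{-cL^{2k}|p|^2}\qquad\qquad|q|\leq L^{-k}
\ee

\noindent{\bf Item 1.} For real $p$ both $\|\hat\Ga_k\|$ and $\|\hat\Ga_{\geq k}\|$ are at most $\theta_k\|\hat\Ga\|$. Also $\|\hat\Ga\|\leq C/|p|$ with $C$ independent of $L$. This gives the Gram constants. Next,
\be
\hat\Ga_k(p)=P(p)\int_{L^{2k}-1}^{L^{2k+2}-1}e^{-v\om(p)}dv
\ee
This is analytic and vanishes at $p=0$. For $|q|\leq3\kappa L^{-k-1}$ its value at $p+iq$ is bounded by $CL^{2k}(|p|+L^{-k})e^{-cL^{2k}|p|^2}$. Each difference operator adds a factor $C(|p|+L^{-k})$. Shifting the contour in the direction of $x$ gives $\Ga_k^\sharp(x)\leq Ce^{-\kappa|x|/L^{k+1}}$, which suffices.
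\bigskip

\noindent{\bf Item 2.} The function $\Theta_k$ is bilinear in $\Ga_k$ and $\Ga_{\geq k}+\Ga_{\geq k+1}$, and the latter is $O(L^{-k})$. This gives the pointwise bound, and it justifies Parseval's formula. By (\ref{cov}),
\[
\hat\Ga_{12}(p)\hat\Ga_{21}(-p)-\hat\Ga_{11}(p)\hat\Ga_{22}(-p)=(1+O(|p|))/\om(p)
\]
Therefore
\[
\sum_x\Theta_k(x)=\int_{L^{2k}-1}^{L^{2k+2}-1}dv\int2(1+O(|p|))e^{-2v\om(p)}\frac{dp}{(2\pi)^2}
\]
The inner integral is bounded, and it equals $(4\pi v)^{-1}+O(v^{-3/2})$ for $v\geq1$. So the sum is $B+O(L^{-k})$.

The sum over $k$ telescopes to $-\det\Ga(x)$. Subtract from $\hat\Ga$ the function $i\ga\cdot p/|p|^2$, smoothly cut off near the origin. The derivatives of order $l$ of the difference are $O(|p|^{-l})$. By a dyadic decomposition its Fourier transform is $O(|x|^{-2})$. Hence $\Ga(x)=-\ga\cdot x/(2\pi|x|^2)+O(|x|^{-2})$. Finally $\det(\ga\cdot x)=-|x|^2$.
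\bigskip

\noindent{\bf Item 3.} Here all constants are independent of $L$. Let $m=\mu L^{-k}$ and $|q|\leq5c_0|m|$, and consider the matrix $\hat Q+m\theta_kJ$ at $p+iq$. It differs from $\hat Q(p)$ by $O(|m|)$, and $\|\hat Q(p)^{-1}\|\leq C/|p|$. So if $|p|\geq A|m|$ with $A$ large, its inverse is $O(1/|p|)$.

If $|p|\leq A|m|$ the matrix is $i\ga\cdot p+mJ+O(c_0|m|)$. Since $J$ anticommutes with the $\ga_j$, the matrix $i\ga\cdot p+mJ$ is $(|p|^2+m^2)^{1/2}$ times a unitary. So for small $c_0$ the inverse is $O(1/|m|)$. Thus $\hat\Ga_*$ is analytic in this strip, and by (\ref{gauss})
\be
\|\hat\Ga_*(p+iq)\|\leq\frac{Ce^{-cL^{2k}|p|^2}}{|p|+|m|}
\ee
This gives the Gram constant, and a contour shift gives the bound on $\|\Ga_*\|_\infty$. For the last bound we use the Schwarz inequality, and then Parseval's formula on the four contours $q=(\pm3\nu,\pm3\nu)$. We obtain
\[
\sum_x\Ga_*^\sharp(x)\leq C\nu^{-1}\Big(\sum_xe^{2\nu|x|}\Ga_*^\sharp(x)^2\Big)^{1/2}\leq C\nu^{-1}L^k\big(\log(1/|\mu|)\big)^{1/2}
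\]
This is at most $CL^{2k}|\mu|^{-3/2}$. \qed

\section{The infinite volume limit}\label{volume}

We prove Lemma \ref{limit}. Fix $\de\neq0$, and with it $n$ and $\mu$. Then only finitely many covariances are used, namely $-D^{-1},\Ga_0,\dots,\Ga_{n-1},\Ga_*$. Each has a continuous symbol and an exponentially decaying kernel. We let $\beta'$ vary in a complex neighborhood of $\beta$, keeping $n$ and $\mu$ fixed. If the neighborhood is small, all convergence conditions continue to hold with room to spare.

Let $\pi$ be the homomorphism which sends the field on $\bbZ^2$ to the antiperiodic field on $\La$. It is bounded in each of our norms, since it annihilates all monomials of large degree. The antiperiodic momenta avoid $p=0$. So the integral $Z^F$ can be carried out in the same steps as in the text, with each of the above covariances $\Ga$ replaced by
\be\label{periodic}
\Ga^\La(x)=\sum_{j\in\bbZ^2}(-1)^{j_1+j_2}\Ga\big(x+(j_1\ell_1,j_2\ell_2)\big)
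\ee
The normalization constants are nonzero, and they are independent of $\beta'$ and $A$. We have $\Ga^\La\to\Ga$ pointwise as $\ell_1,\ell_2\to\infty$. The Gram constant of $\Ga^\La$ is given by a Riemann sum, so it is eventually at most $2h_0$.

Apply (\ref{tree}) on the torus and insert (\ref{periodic}) in each tree line, working outward from the first vertex. In the term $j$ we translate the vertex at the far end of the line by the corresponding period. An odd number of its fields remain, so this absorbs the sign. The sum over positions in $\La$ and over $j$ then becomes a sum over $\bbZ^2$.

Hence the torus transformation is the image under $\pi$ of a modified version of (\ref{map}) on $\bbZ^2$. In this version the tree lines carry $\Ga$ and the exponential in (\ref{tree}) carries $\Ga^\La$. Lemma \ref{treelem} holds for it with the same proof, since $2h_0\leq h/8$. That the convergent series represents the logarithm of the integral follows by analytic continuation in a parameter multiplying the interaction.

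For polynomial arguments each term of the modified map converges in norm to the corresponding term of (\ref{map}), by dominated convergence in the positions. Polynomials are dense and the bounds are uniform in $\La$. So the modified maps take convergent sequences of arguments to convergent sequences. By induction on the finitely many steps, they are all defined for large $\ell_1,\ell_2$, and
\[
e(F^\La_\fin)\to e(F_\fin)\qquad e(O^\La_\fin)\to e(O_\fin)\qquad e(W^\La_\fin(x))\to e(W_\fin(x))
\]
The convergence is locally uniform in $\beta'$. The second bound of Lemma \ref{treelem} shows that $e(W^\La_\fin(x))$ decays exponentially in $x$, uniformly in $\La$.

Up to a constant and terms of third order in $A$, $\log Z^F$ is the constant term of (\ref{triple}) for the final triple. There $y$ is summed over $\La$, $x$ is summed over $\bbZ^2$, and $A$ is extended periodically. So the second derivative in $A_{(0,i)},A_{(x,i')}$ is the sum of $e(W^\La_\fin)$ over the periodic images of $x$. This converges to $e(W_\fin(x))$. Also $|\La|^{-1}\log(Z^F(\beta')/Z^F(\beta))$ converges to an analytic function of $\beta'$, together with its derivatives. For $X=\cE$ a constant source is a shift of $\beta$, so the first two derivatives are as stated. Lemma \ref{sector} transfers these limits from $Z^F$ to $Z$. \qed

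\end{document}
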